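\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Non-minimal Calabi dream surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a blow-up of a minimal surface of non-negative Kodaira dimension at any number of very general points has a constant scalar curvature K\"ahler metric in every K\"ahler class if and only if all its contractible curves are log canonical. This criterion also holds for every non-projective K\"ahler surface, but it fails for some special blow-ups of $K3$ surfaces.
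\end{abstract}

\sloppy

\maketitle

\section{Introduction}
\label{section:intro}

Calabi introduced extremal metrics in the hope of finding a canonical representative in every K\"ahler class. Following Chen and Cheng \cite{CC}, we call a compact K\"ahler manifold a \emph{Calabi dream manifold} if each of its K\"ahler classes contains an extremal metric. Their paper raises the following

\begin{problem*}[Chen--Cheng]
Describe the Calabi dream surfaces.
\end{problem*}

We consider surfaces $S$ with Kodaira dimension $\kappa(S)\geqslant 0$. On such a surface a non-zero holomorphic vector field has no zeros \cite{Lieberman}, so every extremal metric is a constant scalar curvature K\"ahler (cscK) metric. For cscK metrics on rational surfaces, see \cite{MG}.

Surfaces with $c_1=0$ are Calabi dream surfaces by Yau's theorem. So are surfaces with $c_1<0$ and no curves of negative self-intersection \cite{CC}. The latter result goes back to an observation of Donaldson and relies on the $J$-equation \cite{Chen,SW}. In the opposite direction, Ross \cite{Ross} found a surface with $c_1<0$ and a K\"ahler class without cscK metrics. Panov and Ross \cite{PR} then showed that any contractible divisor of arithmetic genus at least two produces such a class.

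Less is known when $S$ is not minimal. Its minimal model has a cscK metric \cite{JSS}, so the gluing theorem of Arezzo and Pacard \cite{AP} gives cscK metrics on $S$ in which the exceptional curves are very small. Criteria of Dervan's type \cite{Dervan} involve the $\alpha$-invariant of the class, which is difficult to control on the whole K\"ahler cone. We know of no non-minimal surface with $\kappa\geqslant 0$ that has been shown in the literature to be a Calabi dream surface.

We say that a reduced curve $Z\subset S$ is \emph{contractible} if the intersection matrix of its components is negative definite. We say that it is \emph{log canonical} if the normal surface obtained by contracting it has log canonical singularities. Our main theorem is the following.

\begin{theorem}
\label{theorem:main}
Let $S$ be a compact K\"ahler surface with $\kappa(S)\geqslant 0$. Assume that one of the following conditions holds:
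\begin{itemize}
\item[$(\mathrm{A})$] $S$ is not projective;
\item[$(\mathrm{B})$] $S$ is projective, and it is the blow-up of its minimal model at distinct points, none of which lies on a (possibly singular) rational curve.
\end{itemize}
Then $S$ is a Calabi dream surface if and only if every contractible curve on $S$ is log canonical.
\end{theorem}

The number of points is arbitrary, so $K_S^2$ is not bounded from below. In case $(\mathrm{A})$ the points may also be infinitely near. A projective surface with $\kappa\geqslant 0$ contains at most countably many rational curves, so $(\mathrm{B})$ holds for very general points.

\begin{corollary}
\label{corollary:non-projective}
Let $S_0$ be a minimal non-projective compact K\"ahler surface. Then the blow-up of $S_0$ at any finite set that avoids its finitely many rational curves is a Calabi dream surface.
\end{corollary}

For projective surfaces, the theorem turns the problem into a question of Nagata type.

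\begin{corollary}
\label{corollary:Nagata}
Let $S_0$ be a surface of general type with Picard number one, and let $S$ be its blow-up at very general points. Then $S$ is a Calabi dream surface if and only if the exceptional curves of the blow-up are its only irreducible curves of negative self-intersection.
\end{corollary}

\begin{example}
Let $S_0$ be a projective surface with $\kappa(S_0)\geqslant 0$ whose N\'eron--Severi group is generated by an ample class $H$ with $H^2=d^2$ for a positive integer $d$. A very general quartic in $\mathbb{P}^3$ is such a surface. Let $S$ be the blow-up of $S_0$ at a very general point, with exceptional curve $E$. Then $H-dE$ is nef by \cite{Steffens}, so $E$ is the only negative curve on $S$. Hence $S$ is a Calabi dream surface.
\end{example}

The ``only if'' part of Theorem~\ref{theorem:main} needs neither $(\mathrm{A})$ nor $(\mathrm{B})$, and it is a variant of the arguments in \cite{PR,Odaka}. For the ``if'' part we use the valuative criterion for cscK metrics, recalled in Theorem~\ref{theorem:valuative}. We estimate the $\beta$-invariant of that criterion by an integral over a family of nef classes, and we show that the integrand is non-negative. The main obstacle is that $K_S^2$ may be negative, so that the Hodge index theorem gives no useful bound for $K_S$. We overcome it by passing to the positive part of a suitable log canonical divisor.

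It would be natural to guess that contractible curves account for every K\"ahler class without cscK metrics when $\kappa\geqslant 0$. Our second theorem shows that they do not. In particular, the condition on rational curves in $(\mathrm{B})$ cannot be removed.

\begin{theorem}
\label{theorem:K3}
Let $S_0$ be an elliptic $K3$ surface of Picard number $10$ with a section and a fibre of type $\mathrm{II}^*$. Let $S$ be the blow-up of $S_0$ at $k\geqslant 30$ distinct points of the section that lie on smooth fibres. Then every contractible curve on $S$ is log canonical, but $S$ is not a Calabi dream surface.
\end{theorem}

We do not have a criterion that covers all projective surfaces blown up at points on rational curves or at infinitely near points, and we do not treat ruled surfaces.

Section~\ref{section:preliminaries} reduces the existence of a cscK metric to an inequality between intersection numbers. The ``only if'' part of Theorem~\ref{theorem:main} is proved in Section~\ref{section:necessity}. Section~\ref{section:blow-ups} contains the one estimate that depends on $(\mathrm{A})$ or $(\mathrm{B})$. We use it in Section~\ref{section:sufficiency} to finish the proof of Theorem~\ref{theorem:main} and its corollaries. Theorem~\ref{theorem:K3} is proved in Section~\ref{section:K3}.

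\section{Preliminaries}
\label{section:preliminaries}

Let $S$ be a compact K\"ahler surface, and put $K=K_S$. A class means an element of $H^{1,1}(S,\mathbb{R})$, and divisors have real coefficients. For a class $L$ with $L^2>0$, we put
$$
\mu=\mu(L)=\frac{K\cdot L}{L^2}.
$$
The map $\pi\colon\widetilde{S}\to S$ will always be a composition of blow-ups of points. We omit $\pi^*$ in intersection numbers. For an irreducible curve $F\subset\widetilde{S}$, its log discrepancy is $A(F)=1+\ord_F(K_{\widetilde{S}/S})$.

For a contractible curve $Z\subset S$, let $\Gamma_Z$ be the unique divisor supported on $Z$ such that $K+\Gamma_Z$ has degree zero on each component of $Z$. Then $Z$ is log canonical if and only if
\begin{equation}
\label{equation:lc}
\ord_F(\pi^*\Gamma_Z)\leqslant A(F)
\end{equation}
for all $\pi$ and $F$ (see \cite[\S4.1]{KM}). This can be checked separately on the connected components of $Z$. We use the negativity lemma \cite[Lemma~3.41]{KM} in the following form.

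\begin{lemma}
\label{lemma:negativity}
Let $Z$ be a contractible curve, and let $R$ be a divisor of non-positive degree on each component of $Z$. Assume that $R$ has non-negative coefficients along all other irreducible curves that meet $Z$. Then $R$ has non-negative coefficients along the components of $Z$.
\end{lemma}

By \cite{Boucksom}, a pseudoeffective class $\theta$ has a Zariski decomposition $\theta=P+N$. Here $P$ is nef, $N$ is an effective divisor with contractible support, and $P\cdot N=0$. If $\theta=P'+N'$ with $P'$ nef and $N'$ an effective divisor, then $N\leqslant N'$. A pseudoeffective class that is non-negative on all curves is nef, because then $N^2=\theta\cdot N\geqslant 0$. One has $\vol(\theta)=P^2$. The volume is continuous and vanishes outside the big cone. At a big class its derivative in a direction $\eta$ equals $2P\cdot\eta$ (see \cite{Deng}). In particular, it is locally Lipschitz.

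Let $\mathcal{P}$ be the closure of the component of $\{\theta^2>0\}$ that contains the K\"ahler classes. This is a convex cone containing all nef classes. The next lemma is the reverse Khovanskii--Teissier inequality for surfaces.

\begin{lemma}
\label{lemma:Hodge}
If $P,M,Q\in\mathcal{P}$ and $Q^2>0$, then $(P\cdot M)Q^2\leqslant 2(P\cdot Q)(M\cdot Q)$.
\end{lemma}

\begin{proof}
Write $P=pQ+P'$ and $M=mQ+M'$ with $P',M'\in Q^\perp$. Then $p,m\geqslant 0$, $-(P')^2\leqslant p^2Q^2$ and $-(M')^2\leqslant m^2Q^2$. Since $Q^\perp$ is negative definite, we get $P'\cdot M'\leqslant pmQ^2$. Hence $P\cdot M\leqslant 2pmQ^2$.
\end{proof}

We also need a Zariski decomposition along finitely many curves for a class that may not be pseudoeffective. We obtain it by an extremal argument in the spirit of \cite{Bauer}.

\begin{lemma}
\label{lemma:Zariski}
Let $C_1,\ldots,C_m$ be distinct irreducible curves. Let $\theta$ be a class such that $\theta\cdot M\geqslant 0$ for every effective nef divisor $M$ supported on these curves. Then there is an effective divisor $N$ supported on them such that $\Supp(N)$ is contractible and $(\theta-N)\cdot C_i\geqslant 0$ for all $i$, with equality if $C_i\subset\Supp(N)$.
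\end{lemma}

\begin{proof}
By Farkas' lemma, the hypothesis says that some effective divisor $N=\sum n_iC_i$ satisfies $(\theta-N)\cdot C_i\geqslant 0$ for all $i$. Take one with the smallest sum $\sum n_i$. If $n_i>0$ and $(\theta-N)\cdot C_i>0$, then $n_i$ can be decreased, which is impossible. If $\Supp(N)$ is not contractible, then it supports a non-zero effective nef divisor $M$ by the Perron--Frobenius theorem. Then $N$ can be replaced by $N-sM$ for small $s>0$, which is again impossible.
\end{proof}

Fix a K\"ahler class $L$. Since its $\alpha$-invariant is positive \cite{Tian}, there is a number $\alpha>0$ such that, for all $\pi$ and $F$,
\begin{equation}
\label{equation:alpha}
\alpha s\leqslant A(F)\quad\text{whenever $\pi^*L-sF$ is pseudoeffective}.
\end{equation}

A \emph{divisorial measure} is a probability measure $\xi=\sum_{i=1}^m\xi_i\delta_{v_i}$ with $\xi_i>0$ and $v_i=a_i\ord_{F_i}$. Here each $a_i$ is a non-negative rational number, and the $F_i$ are irreducible curves on some $\widetilde{S}$, not necessarily distinct. For $t\in\mathbb{R}^m$ and $\lambda\in\mathbb{R}$, let $\Delta_\lambda$ be the smallest effective divisor on $\widetilde{S}$ such that $v_i(\Delta_\lambda)\geqslant\lambda-t_i$ whenever $a_i>0$. Let $t_\infty=\min\{t_i\mid a_i=0\}$, with $\min\varnothing=+\infty$. Put
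$$
f_L(t)=\tau+\frac{1}{L^2}\int_\tau^{t_\infty}\vol\big(\pi^*L-\Delta_\lambda\big)\,d\lambda,
$$
where $\tau$ is any number with $\tau\leqslant\min t_i$. The energy, the entropy and the $\beta$-invariant of $\xi$ are
\begin{gather*}
\|\xi\|_L=\sup_{t\in\mathbb{R}^m}\Big(f_L(t)-\sum_i\xi_it_i\Big),\qquad \Ent(\xi)=\sum_i\xi_ia_iA(F_i),\\
\beta_L(\xi)=\Ent(\xi)+\frac{d}{ds}\Big|_{s=0}\|\xi\|_{L+sK}.
\end{gather*}
The following criterion is due to Boucksom and Jonsson \cite{BJ} and Li \cite{Li} for polarized manifolds, and to Mesquita-Piccione and Witt Nystr\"om \cite{MW} for arbitrary K\"ahler classes. It rests on the existence theorem of \cite{CC}.

\begin{theorem}[{\cite{MW}}]
\label{theorem:valuative}
The derivative in the definition of $\beta_L(\xi)$ exists. If there is $\delta>0$ such that $\beta_L(\xi)\geqslant\delta\|\xi\|_L$ for every divisorial measure $\xi$, then $L$ contains a cscK metric.
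\end{theorem}

\begin{definition}
A \emph{slice} of $L$ is an effective divisor $D$ on some $\widetilde{S}$ such that the class $Q=\pi^*L-D$ is nef and big. We put
$$
b(D)=\sum_{F\subset\Supp(D)}A(F)\,Q\cdot F,\qquad \overline{D}=\pi_*D,\qquad \overline{Q}=\pi_*Q=L-\overline{D}.
$$
\end{definition}

\begin{remark}
\label{remark:slices}
The number $b(D)$ does not change if we pull $D$ back by a further blow-up. By \eqref{equation:alpha}, we have $b(D)\geqslant\alpha\,Q\cdot D$. The class $\overline{Q}$ is non-negative on all curves, and $\overline{Q}^2\geqslant Q^2$. Lemma~\ref{lemma:negativity} gives $D\geqslant\pi^*\overline{D}$. Finally, if a $\pi$-exceptional curve $F$ is not contained in $\Supp(D)$, then $Q\cdot F=-D\cdot F\leqslant 0$, so that $Q\cdot F=0$.
\end{remark}

For a single valuation, Dervan and Legendre \cite{DL} express $\beta_L$ as an integral of volumes and their derivatives. The proof of the next result uses a similar expression for measures.

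\begin{proposition}
\label{proposition:slices}
Assume that there is $\epsilon\in(0,1)$ such that
\begin{equation}
\label{equation:slice}
K\cdot Q+(1-\epsilon)b(D)\geqslant\mu Q^2
\end{equation}
for every slice $D$ of $L$. Then $L$ contains a cscK metric.
\end{proposition}

\begin{proof}
Let $\xi$ be a divisorial measure. The volume in the definition of $f_L(t)$ is at most $L^2$. Therefore \eqref{equation:alpha} gives
\begin{equation}
\label{equation:f-bound}
f_L(t)\leqslant t_i+\frac{a_iA(F_i)}{\alpha}
\end{equation}
for every $i$. Averaging over $i$, we get $\Ent(\xi)\geqslant\alpha\|\xi\|_L$. The function $f_L(t)-\sum\xi_it_i$ is continuous and invariant under adding the same constant to all $t_i$. By \eqref{equation:f-bound}, it attains its supremum at some point $t$, which we now fix.

Let $J$ be the bounded interval of those $\lambda\in(\tau,t_\infty)$ for which $\pi^*L-\Delta_\lambda$ is big. For $\lambda\in J$, let $Q_\lambda+N_\lambda$ be the Zariski decomposition of this class. Then $D_\lambda=\Delta_\lambda+N_\lambda$ is a slice. The components of $N_\lambda$ contribute nothing to $b(D_\lambda)$.

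Take an irreducible curve $F\subset\widetilde{S}$ and $s>0$. Replace $t_i$ by $t_i+sa_i$ for all $i$ with $F_i=F$. This changes the coefficient $d(\lambda)$ of $F$ in $\Delta_\lambda$ to $\max\{d(\lambda)-s,0\}$ and leaves the other coefficients unchanged. The volumes do not decrease, so the maximality of $t$ and Fatou's lemma give
$$
\sum_{F_i=F}\xi_ia_i\geqslant\frac{2}{L^2}\int_{\{\lambda\in J\,:\,d(\lambda)>0\}}Q_\lambda\cdot F\,d\lambda.
$$
Multiplying by $A(F)$ and summing over $F$, we obtain
\begin{equation}
\label{equation:entropy}
\Ent(\xi)\geqslant\frac{2}{L^2}\int_Jb(D_\lambda)\,d\lambda.
\end{equation}

For small $s\geqslant 0$, we have
$$
\|\xi\|_{L+sK}\geqslant\tau+\frac{1}{(L+sK)^2}\int_J\vol\big(\pi^*(L+sK)-\Delta_\lambda\big)\,d\lambda-\sum_i\xi_it_i,
$$
with equality at $s=0$. The volume is locally Lipschitz, so we may differentiate under the integral. This gives
$$
\frac{d}{ds}\Big|_{s=0}\|\xi\|_{L+sK}\geqslant\frac{2}{L^2}\int_J\big(K\cdot Q_\lambda-\mu Q_\lambda^2\big)\,d\lambda.
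$$
Together with \eqref{equation:slice} and \eqref{equation:entropy}, this yields $\beta_L(\xi)\geqslant\epsilon\Ent(\xi)\geqslant\epsilon\alpha\|\xi\|_L$. Now apply Theorem~\ref{theorem:valuative}.
\end{proof}

\section{Surfaces with a non-log canonical curve}
\label{section:necessity}

Let $S$ be a compact K\"ahler surface with $\kappa(S)\geqslant 0$. Here we establish the ``only if'' part of Theorem~\ref{theorem:main}.

\begin{theorem}
\label{theorem:necessity}
If $S$ contains a contractible curve that is not log canonical, then $S$ is not a Calabi dream surface.
\end{theorem}

Let $L$ be a nef and big class on $S$. Let $D\neq 0$ be an effective $\mathbb{Q}$-divisor on $\widetilde{S}$ such that $\pi^*L-D$ is nef and $\Sigma=\Supp(D)$ has simple normal crossings. Put $W=K_{\widetilde{S}}+\Sigma$ and
$$
\Phi(L,D)=\int_0^1\Big(W\cdot(L-sD)-\mu\,(L-sD)^2\Big)\,ds.
$$
Since $W\cdot L=\mu L^2+L\cdot\Sigma$, we have
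\begin{equation}
\label{equation:Phi}
2\Phi(L,D)=2L\cdot\Sigma-W\cdot D+2\mu\,L\cdot D-\frac{2}{3}\mu D^2.
\end{equation}
The next lemma is the slope inequality of Ross and Thomas \cite{RT}, improved by a base change as in \cite{Odaka}.

\begin{lemma}
\label{lemma:Phi}
If $S$ is a Calabi dream surface, then $\Phi(L,D)\geqslant 0$.
\end{lemma}

\begin{proof}
By continuity, we may add a small K\"ahler class to $L$. Thus we may assume that $L$ contains a cscK metric.

Write $D=uG$, where $u>0$ and $G$ is an integral divisor. Let $m$ be a positive integer divisible by all non-zero coefficients of $G$. Since $-G$ is $\pi$-nef, there is an ideal sheaf $\mathcal{I}$ on $S$ with $\mathcal{I}\mathcal{O}_{\widetilde{S}}=\mathcal{O}_{\widetilde{S}}(-G)$ by \cite[Theorem~12.1]{Lipman}. Let $z$ be an affine coordinate on $\mathbb{P}^1$. Denote by $\mathcal{S}$ and $\widetilde{\mathcal{S}}$ the normalized blow-ups of $S\times\mathbb{P}^1$ and $\widetilde{S}\times\mathbb{P}^1$ along the ideal $\mathcal{I}+(z^m)$. Let $\mathcal{E}$ be the Cartier divisor defined by this ideal, let $f$ be the fibre over $z=0$, and put $\mathcal{A}=L-u\mathcal{E}$.

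On $\widetilde{\mathcal{S}}$ the divisors $G-\mathcal{E}$ and $mf-\mathcal{E}$ are effective and disjoint. Hence the class
$$
\mathcal{A}+umf=L+u(mf-\mathcal{E})=(L-D)+umf+u(G-\mathcal{E})
$$
is nef. So $(\mathcal{S},\mathcal{A})$ is a limit of K\"ahler test configurations for $(S,L)$. A class containing a cscK metric is $K$-semistable \cite{DR,SD}, which gives
\begin{equation}
\label{equation:DF}
K_{\mathcal{S}/\mathbb{P}^1}\cdot\mathcal{A}^2-\frac{2}{3}\mu\,\mathcal{A}^3\geqslant 0.
\end{equation}

By the projection formula, we may compute the left hand side on $\widetilde{\mathcal{S}}$. The ideal we blow up on $\widetilde{S}\times\mathbb{P}^1$ is monomial with respect to the divisor $\Sigma\times\mathbb{P}^1+f$. There is one exceptional divisor over each component of $\Sigma$. It has log discrepancy zero with respect to that divisor, and it has multiplicity one in $f$ by the choice of $m$. Therefore
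$$
K_{\widetilde{\mathcal{S}}/\mathbb{P}^1}=W-\Sigma',
$$
where $\Sigma'$ is the proper transform of $\Sigma\times\mathbb{P}^1$. The divisor $\Sigma'$ is disjoint from $mf-\mathcal{E}$, so $\Sigma'\cdot\mathcal{A}^2=-2um\,L\cdot\Sigma$.

For classes $\theta$ and $\theta'$ on $\widetilde{S}$, we have $\theta\cdot\theta'\cdot\mathcal{E}=0$. The relation $(G-\mathcal{E})(mf-\mathcal{E})=0$ then gives $\theta\cdot\mathcal{E}^2=-m\,\theta\cdot G$ and $\mathcal{E}^3=-mG^2$. Thus
$$
W\cdot\mathcal{A}^2=-um\,W\cdot D,\qquad \mathcal{A}^3=um\big(D^2-3L\cdot D\big).
$$
By \eqref{equation:Phi}, the left hand side of \eqref{equation:DF} equals $2um\,\Phi(L,D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:necessity}]
Let $Z$ be a connected contractible curve that is not log canonical. Choose $\pi$ such that it is an isomorphism outside $Z$, the curve $\Sigma=\pi^{-1}(Z)=F_1+\cdots+F_m$ has simple normal crossings, and $F_1$ violates \eqref{equation:lc}. Then
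$$
W=K_{\widetilde{S}}+\Sigma=\pi^*(K+\Gamma_Z)+\sum_jc_jF_j
$$
with $c_1<0$. Let $G$ be the $\mathbb{Q}$-divisor supported on $\Sigma$ such that $G\cdot F_1=-1$ and $G\cdot F_j=0$ for $j\neq 1$. All its coefficients are positive, because $\Sigma$ is connected and contractible. Moreover, $W\cdot G=-c_1$.

Let $H$ be a K\"ahler class. There is a divisor $R$ with support $Z$ and positive coefficients such that $L=H+R$ has degree zero on each component of $Z$. Then $L$ is nef and big. For a small rational $u>0$, the divisor $\pi^*R-uG$ is effective, and $\pi^*L-uG$ is non-negative on every $F_j$. So $\pi^*L-uG$ is nef. By \eqref{equation:Phi}, we have
$$
2\Phi(L,uG)=c_1u-\frac{2}{3}\mu u^2G^2,
$$
which is negative for small $u$. The theorem follows from Lemma~\ref{lemma:Phi}.
\end{proof}

\section{Blow-ups away from rational curves}
\label{section:blow-ups}

Let $S$ be a surface that satisfies the hypotheses of Theorem~\ref{theorem:main}. Let $D$ be a slice of a K\"ahler class $L$, and let $Q=\pi^*L-D$. Note that $K\cdot Q\geqslant 0$, because $\kappa(S)\geqslant 0$. We cannot apply Lemma~\ref{lemma:Hodge} to $K$, which need not lie in $\mathcal{P}$. This section provides a substitute.

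\begin{theorem}
\label{theorem:key}
Let $M$ be an effective nef divisor on $S$ with $\Supp(M)\subset\Supp(\overline{D})$. Then
$$
(K\cdot M)\,Q^2\leqslant 2\big(K\cdot Q+b(D)\big)\,\big(\overline{Q}\cdot M\big).
$$
\end{theorem}

If $S$ is not projective, then the intersection form on its real N\'eron--Severi space is negative semidefinite \cite[Chapter~IV]{BHPV}. Since $M^2\geqslant 0$, the class of $M$ lies in the kernel of this form. So $K\cdot M=0$, and the inequality holds.

From now on, we assume $(\mathrm{B})$. Let $\sigma\colon S\to S_0$ be the morphism to the minimal model, and let $E_1,\ldots,E_r$ be its exceptional curves. Then $K=\sigma^*K_{S_0}+\sum E_i$, and $K_{S_0}$ is nef.

Denote by $M_{\mathrm{red}}$ the reduced divisor with the same support as $M$. By Remark~\ref{remark:slices}, we may assume that the reduced curve $\Sigma=\pi^{-1}(M_{\mathrm{red}})$ has simple normal crossings. Put
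$$
W=K_{\widetilde{S}}+\Sigma=\pi^*K+R.
$$
The divisor $R$ has coefficient $A(F)$ along each component $F$ of $\Sigma$, and coefficient $A(F)-1$ along any other irreducible curve $F$. So $R$ is effective and $\pi_*R=M_{\mathrm{red}}$. Let $W=P+N$ be the Zariski decomposition.

\begin{lemma}
\label{lemma:PQ}
One has $P\cdot Q\leqslant K\cdot Q+b(D)$.
\end{lemma}

\begin{proof}
By Remark~\ref{remark:slices}, every component $F$ of $R$ either lies in $\Supp(D)$ or satisfies $Q\cdot F=0$. Hence $P\cdot Q\leqslant W\cdot Q=K\cdot Q+R\cdot Q\leqslant K\cdot Q+b(D)$.
\end{proof}

\begin{lemma}
\label{lemma:rational}
All components of $N$ are rational, and $\pi_*N\leqslant M_{\mathrm{red}}+\sum E_i$.
\end{lemma}

\begin{proof}
Run the minimal model program for the pair $(\widetilde{S},\Sigma)$ (see \cite[Theorem~3.47]{KM}). Since $W$ is pseudoeffective, we obtain a birational morphism $g\colon\widetilde{S}\to S'$ such that $K_{S'}+g_*\Sigma$ is nef and $W-g^*(K_{S'}+g_*\Sigma)$ is effective and $g$-exceptional. The latter divisor is therefore $N$. The curves contracted by $g$ are rational by the cone theorem.

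The class $W$ is also the sum of the nef class $\pi^*\sigma^*K_{S_0}$ and the effective divisor $R+\sum\pi^*E_i$. So $N\leqslant R+\sum\pi^*E_i$, which gives the second assertion.
\end{proof}

\begin{lemma}
\label{lemma:E}
Let $E$ be one of the curves $E_1,\ldots,E_r$, and assume that $E\cdot M>0$. Then the coefficient of $E$ in $\pi_*N$ is at most its coefficient in $M_{\mathrm{red}}$.
\end{lemma}

\begin{proof}
We may assume that the proper transform $\widetilde{E}$ of $E$ lies in $\Supp(N)$. Let $Z$ be the connected component of $\Supp(N)$ that contains $\widetilde{E}$, and let $N_Z$ be the part of $N$ supported on $Z$. The set $\sigma(\pi(Z))$ is connected and contains the point $\sigma(E)$. By Lemma~\ref{lemma:rational}, it is either this point or a union of rational curves. Condition $(\mathrm{B})$ excludes the second possibility. Thus $Z\subset\pi^{-1}(E)$.

Since $E\cdot M>0$, there is a component $C\neq E$ of $M$ with $C\cdot E>0$. Put
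$$
a=\frac{1}{C\cdot E},\qquad R'=R-a\pi^*C=W-\pi^*(K+aC).
$$
Then $(K+aC)\cdot E=0$. Hence, for every component $F$ of $Z$, we have
$$
R'\cdot F=W\cdot F=N_Z\cdot F.
$$

We claim that $R'$ has a non-negative coefficient along every irreducible curve $F$ that meets $Z$. If $F$ is not $\pi$-exceptional, this follows from $a\leqslant 1$. Otherwise $x=\pi(F)$ is a point of $E$. If $x\notin C$, the coefficient is the same as in $R$. If $x\in C$, then $F\subset\Sigma$, and the coefficient equals $A(F)-a\ord_F(\pi^*C)$. This is non-negative, because $\operatorname{mult}_x(aC)\leqslant aC\cdot E=1$, so that $(S,aC)$ is log canonical at $x$.

Applying Lemma~\ref{lemma:negativity} to $R'-N_Z$, we get
$$
\ord_{\widetilde{E}}(N)\leqslant\ord_{\widetilde{E}}(R')=\ord_{\widetilde{E}}(R)=\ord_E(M_{\mathrm{red}}),
$$
as required.
\end{proof}

By Lemmas~\ref{lemma:rational} and \ref{lemma:E}, the divisor $M_{\mathrm{red}}-\pi_*N$ can have negative coefficients only along curves on which $M$ has degree zero. Since $M$ is nef, we get
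$$
P\cdot M=K\cdot M+\big(M_{\mathrm{red}}-\pi_*N\big)\cdot M\geqslant K\cdot M.
$$
Now Lemmas~\ref{lemma:Hodge} and \ref{lemma:PQ} give
$$
(K\cdot M)\,Q^2\leqslant(P\cdot M)\,Q^2\leqslant 2(P\cdot Q)(Q\cdot M)\leqslant 2\big(K\cdot Q+b(D)\big)\big(\overline{Q}\cdot M\big).
$$
This proves Theorem~\ref{theorem:key}.

\section{Surfaces with only log canonical curves}
\label{section:sufficiency}

Let $S$ be a surface that satisfies the hypotheses of Theorem~\ref{theorem:main}, and let $L$ be a K\"ahler class on it. In view of Theorem~\ref{theorem:necessity}, it remains to prove the following.

\begin{theorem}
\label{theorem:sufficiency}
If every contractible curve on $S$ is log canonical, then $L$ contains a cscK metric.
\end{theorem}

We will check the hypothesis of Proposition~\ref{proposition:slices}. Since $\kappa(S)\geqslant 0$, we have $\mu\geqslant 0$ and $K\cdot Q\geqslant 0$ for every slice. If $\mu=0$, then \eqref{equation:slice} is obvious. So we assume that $\mu>0$.

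The areas of curves in a compact K\"ahler manifold are bounded away from zero. Hence there is a constant $c>\mu$ such that $K\cdot C+2\leqslant c\,L\cdot C$ for every irreducible curve $C\subset S$. By adjunction, this gives
\begin{equation}
\label{equation:c}
K\cdot C\leqslant c\,L\cdot C,\qquad -C^2\leqslant c\,L\cdot C.
\end{equation}
With $\alpha$ as in \eqref{equation:alpha}, put $\gamma=\frac{\alpha^2}{\alpha+2\mu}$. Choose $\epsilon\in(0,\frac{1}{2}]$ such that
\begin{equation}
\label{equation:epsilon}
\epsilon\Big(1+\frac{c}{\gamma}\Big)\leqslant\frac{\mu}{c}.
\end{equation}
All these constants depend only on $S$ and $L$.

Suppose that \eqref{equation:slice} fails for a slice $D$. Writing $b=b(D)$, we then have
\begin{equation}
\label{equation:bad}
K\cdot Q+(1-\epsilon)b<\mu Q^2.
\end{equation}
We will derive a contradiction from this.

\begin{lemma}
\label{lemma:LD}
One has $\gamma\,L\cdot D\leqslant b$.
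\end{lemma}

\begin{proof}
By Remark~\ref{remark:slices} and \eqref{equation:bad}, we have $\alpha\,Q\cdot D\leqslant b\leqslant 2\mu Q^2$. Using the Hodge index theorem, we get
$$
L\cdot Q=Q^2+Q\cdot D\leqslant\frac{\alpha+2\mu}{\alpha}Q^2\leqslant\frac{\alpha+2\mu}{\alpha}\cdot\frac{(L\cdot Q)^2}{L^2},
$$
so that $\frac{L\cdot Q}{L^2}\geqslant\frac{\alpha}{\alpha+2\mu}$. Using it once more, we get
$$
\frac{b}{\alpha}\geqslant Q\cdot D=L\cdot D-D^2\geqslant L\cdot D-\frac{(L\cdot D)^2}{L^2}=\frac{L\cdot Q}{L^2}\,L\cdot D\geqslant\frac{\alpha}{\alpha+2\mu}L\cdot D,
$$
which is the required inequality.
\end{proof}

Consider the class
$$
H=\mu\big(L+\overline{Q}\big)+c\epsilon L.
$$
When $D=0$ and $\epsilon=0$, the difference $H-K$ is the class $2\mu L-K$ that governs the $J$-equation \cite{Chen}. Zariski decompositions of classes of this kind are used in \cite{DMS} to study that equation in the unstable case.

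\begin{lemma}
\label{lemma:H}
One has $(H-K)\cdot M\geqslant 0$ for every effective nef divisor $M$ with $\Supp(M)\subset\Supp(\overline{D})$.
\end{lemma}

\begin{proof}
Since $K\cdot Q\geqslant 0$, it follows from \eqref{equation:bad} that $(1-\epsilon)(K\cdot Q+b)<\mu Q^2$. We also have $\overline{Q}\cdot M\leqslant L\cdot M$, because $M$ is nef. So Theorem~\ref{theorem:key} gives
$$
(1-\epsilon)K\cdot M\leqslant 2\mu\,\overline{Q}\cdot M\leqslant\mu\big(L+\overline{Q}\big)\cdot M.
$$
It remains to add the inequality $\epsilon K\cdot M\leqslant c\epsilon\,L\cdot M$, which follows from \eqref{equation:c}.
\end{proof}

Thus we can apply Lemma~\ref{lemma:Zariski} to the class $H-K$ and the components of $\overline{D}$. We obtain an effective divisor $N$ whose support $Z$ is contractible and contained in $\Supp(\overline{D})$. It satisfies
\begin{equation}
\label{equation:N}
(H-K)\cdot\overline{D}\geqslant N\cdot\overline{D},
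\end{equation}
and $(K+N)\cdot C=H\cdot C\geqslant\mu\,L\cdot C$ for every component $C$ of $Z$.

\begin{lemma}
\label{lemma:NQ}
One has $N\cdot\overline{Q}\leqslant\big(1-\frac{\mu}{c}\big)b$.
\end{lemma}

\begin{proof}
We may assume that $N\neq 0$. For every component $C$ of $Z$, it follows from \eqref{equation:c} that
$$
(\Gamma_Z-N)\cdot C=-(K+N)\cdot C\leqslant-\mu\,L\cdot C\leqslant\frac{\mu}{c}C^2<0.
$$
So $\Gamma_Z-N$ is effective by Lemma~\ref{lemma:negativity}. If $a$ is its coefficient along $C$, then $aC^2\leqslant(\Gamma_Z-N)\cdot C\leqslant\frac{\mu}{c}C^2$, which gives $a\geqslant\frac{\mu}{c}$.

The curve $Z$ is log canonical by assumption. In particular, $\Gamma_Z\leqslant Z$, so that
$$
N\leqslant\Gamma_Z-\frac{\mu}{c}Z\leqslant\Big(1-\frac{\mu}{c}\Big)\Gamma_Z.
$$
By Remark~\ref{remark:slices}, we have $\pi^{-1}(Z)\subset\Supp(D)$. Hence \eqref{equation:lc} gives
$$
\pi^*N\leqslant\Big(1-\frac{\mu}{c}\Big)\sum_{F\subset\Supp(D)}A(F)F.
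$$
Intersecting with the nef class $Q$, we get the assertion.
\end{proof}

Recall that $K\cdot L=\mu L^2$ and $Q^2\leqslant\overline{Q}^2$. Therefore
$$
K\cdot Q-\mu Q^2\geqslant\mu\big(L^2-\overline{Q}^2\big)-K\cdot\overline{D}=(H-K)\cdot\overline{D}-c\epsilon\,L\cdot D.
$$
By \eqref{equation:N}, we have $(H-K)\cdot\overline{D}\geqslant N\cdot L-N\cdot\overline{Q}\geqslant-N\cdot\overline{Q}$. Now Lemmas~\ref{lemma:LD} and \ref{lemma:NQ} and the inequality \eqref{equation:epsilon} give
$$
K\cdot Q+(1-\epsilon)b-\mu Q^2\geqslant\Big(\frac{\mu}{c}-\epsilon-\frac{c\epsilon}{\gamma}\Big)b\geqslant 0.
$$
This contradicts \eqref{equation:bad}. Theorem~\ref{theorem:sufficiency} is proved, and so is Theorem~\ref{theorem:main}.

\begin{proof}[Proof of Corollary~\ref{corollary:non-projective}]
Let $S$ be the blow-up. We have $\kappa(S)\geqslant 0$, because a non-projective K\"ahler surface has positive geometric genus. By the classification of surfaces \cite{BHPV}, there are three cases: $S_0$ is a torus without curves, $S_0$ is a $K3$ surface whose irreducible curves are finitely many $(-2)$-curves, or $S_0$ is an elliptic surface all of whose curves lie in fibres.

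Let $Z$ be a connected contractible curve on $S$. In each case, one of the following holds.
\begin{itemize}
\item The curve $Z$ is an exceptional curve of the blow-up. Then $\Gamma_Z=-Z$.
\item The curve $Z$ consists of $(-2)$-curves. Then $\Gamma_Z=0$.
\item The curve $Z$ consists of the proper transform $C$ of a smooth elliptic curve and some of the exceptional curves that meet $C$. Then $\Gamma_Z=C$.
\end{itemize}
So $Z$ is log canonical, and Theorem~\ref{theorem:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:Nagata}]
A very general point of a surface of general type lies on no curve of geometric genus at most one. In particular, $(\mathrm{B})$ holds. If the exceptional curves are the only negative curves, then Theorem~\ref{theorem:main} applies. Suppose that $C$ is another negative curve. Since $S_0$ has no negative curves, the image of $C$ passes through a blown up point, so $p_a(C)\geqslant 2$. The coefficient of $\Gamma_C$ is then $1+\frac{2p_a(C)-2}{-C^2}>1$, and $S$ is not a Calabi dream surface by Theorem~\ref{theorem:necessity}.
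\end{proof}

\section{Blow-ups of an elliptic $K3$ surface}
\label{section:K3}

In this section we prove Theorem~\ref{theorem:K3}, and we use its notation. For $S_0$ one can take any $K3$ surface with N\'eron--Severi lattice $U\oplus E_8(-1)$.

Let $T_0$ be the section, and let $T_1,\ldots,T_9$ be the components of the fibre $F$ of type $\mathrm{II}^*$. We number these $(-2)$-curves so that $T_0,T_1,\ldots,T_8$ form a chain and $T_9$ meets $T_6$. They form a basis of the real N\'eron--Severi space of $S_0$, and
$$
F=T_1+2T_2+3T_3+4T_4+5T_5+6T_6+4T_7+2T_8+3T_9.
$$
Put
$$
Q=6T_0+12T_1+18T_2+24T_3+30T_4+36T_5+42T_6+28T_7+14T_8+21T_9.
$$
Then $Q\cdot T_6=1$ and $Q\cdot T_j=0$ for $j\neq 6$. So $Q$ is nef, $Q^2=42$ and $Q\cdot F=6$.

We use the same letters for divisors on $S_0$ and their pull-backs to $S$. Let $E_1,\ldots,E_k$ be the exceptional curves, so that $K=\sum E_i$. Let $T=T_0-\sum E_i$ be the proper transform of the section. Let $F_i\sim F-E_i$ be the proper transform of the smooth fibre through the $i$-th point.

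\begin{lemma}
\label{lemma:K3-curves}
The only irreducible curves of negative self-intersection on $S$ are $T$, $T_1,\ldots,T_9$, $E_1,\ldots,E_k$ and $F_1,\ldots,F_k$.
\end{lemma}

\begin{proof}
Let $\omega_0,\ldots,\omega_9$ be the basis dual to $T_0,\ldots,T_9$. Any nine of the curves $T_j$ form either the affine diagram $\widetilde{E}_8$ or a union of Dynkin diagrams. So the hyperplane $\omega_j^\perp$ is negative semidefinite, which implies that $\omega_j^2\geqslant 0$. Since $\omega_j\cdot Q>0$, we get $\omega_j\in\mathcal{P}$. Hence a divisor on $S_0$ that is non-negative on $T_0,\ldots,T_9$ has non-negative square.

Let $C$ be an irreducible curve on $S$ that is not in our list. Write $C=C_0-\sum m_iE_i$, where $C_0$ is its image on $S_0$. Put $p=C_0\cdot F$ and $q=C_0\cdot T_0$. Intersecting $C$ with $E_i$, $F_i$ and $T$, we get $0\leqslant m_i\leqslant p$ and $\sum m_i\leqslant q$. So $\sum m_i^2\leqslant pq$. The divisor $C_0-qF$ is non-negative on $T_0,\ldots,T_9$, so that $C_0^2-2pq=(C_0-qF)^2\geqslant 0$. Therefore $C^2\geqslant pq\geqslant 0$.
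\end{proof}

\begin{lemma}
\label{lemma:K3-lc}
Every contractible curve on $S$ is log canonical.
\end{lemma}

\begin{proof}
Let $Z$ be a connected contractible curve. Its components are among those listed in Lemma~\ref{lemma:K3-curves}. The only other curve in that list that meets $F_i$ is $E_i$, and $(F_i+E_i)^2=0$. So if $Z$ contains $F_i$, then $Z=F_i$, and it contracts to a simple elliptic singularity.

Suppose that $Z$ contains none of the curves $F_i$. Note that $Z$ cannot contain all of $T_1,\ldots,T_9$. If $T\not\subset Z$, then $Z$ contracts to a smooth point or to a Du Val point. If $T\subset Z$, we first contract those curves $E_i$ that lie in $Z$. The image of $T$ has self-intersection at most $-2$. The image of $Z$ is either a chain of smooth rational curves, or the union of the images of $T,T_1,\ldots,T_7,T_9$. In the first case it contracts to a cyclic quotient singularity, and in the second to a dihedral one. All these singularities are log canonical.
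\end{proof}

It remains to show that $S$ is not a Calabi dream surface. Put $M=T+(k+2)F$. Since $T^2=-k-2$, we have $M\cdot T=0$, and $M$ is nef. Its support $\Sigma=T+T_1+\cdots+T_9$ has simple normal crossings, and
$$
W=K+\Sigma=T_0+T_1+\cdots+T_9.
$$
We have
\begin{gather*}
M^2=k+2,\qquad Q\cdot M=6(k+2),\qquad K\cdot M=k,\\
K\cdot Q=0,\qquad W\cdot Q=1,\qquad W\cdot M=k+1.
\end{gather*}
For a positive rational number $x$, let $D=xM$ and $L=Q+D$. Then $L$ is nef and big, $L-D$ is nef, and
$$
L^2=42+12(k+2)x+(k+2)x^2,\qquad \mu=\frac{kx}{L^2}.
$$
By the definition of $\Phi$, we get
$$
\Phi(L,D)=1+\frac{(k+1)x}{2}-\mu\Big(42+6(k+2)x+\frac{(k+2)x^2}{3}\Big),
$$
so that
$$
2L^2\,\Phi(L,D)=84-18(k-5)x+14(k+2)x^2+\frac{(k+2)(k+3)}{3}x^3.
$$
For $x=\frac{10}{k}$, the right hand side equals
$$
-96+\frac{900}{k}+\frac{1400(k+2)}{k^2}+\frac{1000(k+2)(k+3)}{3k^3}.
$$
This is a decreasing function of $k$, and its value at $k=30$ is $-\frac{86}{27}$. Thus $\Phi(L,D)<0$, and $S$ is not a Calabi dream surface by Lemma~\ref{lemma:Phi}. Together with Lemma~\ref{lemma:K3-lc}, this proves Theorem~\ref{theorem:K3}.

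\begin{remark}
The divisor $D$ above is nef, and nef divisors never violate slope stability \cite{PR}. There is no conflict, because the base change in Lemma~\ref{lemma:Phi} removes the multiplicities of $D$ from the adjoint class $W$.
\end{remark}

\end{document}
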